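\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{enumerate,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Measurable coboundaries of the modular horocycle flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterise the measurable coboundaries of the horocycle flow on $\SL_2(\Z)\backslash\SL_2(\R)$ among smooth functions which converge rapidly at the cusp. The obstructions are the mean, two distributions for each Maass cusp form, and one for each nontrivial zero of the Riemann zeta function. The proof of necessity uses the recently established zero-free half-plane for that function. Every transfer function is the sum of an $L^2$ function and an explicit series with simple poles along the periodic orbits. We deduce a classification of time changes up to measurable isomorphism, and we show that the measurable Liv\v{s}ic regularity known for compact surfaces fails on every cusped surface of finite area.
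\end{abstract}

\maketitle

\section{Introduction and statement of results}

Given an ergodic flow $(\phi_t)$ on a probability space, an integrable function $f$ is called a \emph{measurable coboundary} if some measurable $h$ satisfies $\int_0^Tf\circ\phi_t\,dt=h\circ\phi_T-h$ a.e.\ for each $T$. The \emph{transfer function} $h$ is unique up to a constant, and if it is square-integrable we call $f$ an \emph{$L^2$ coboundary}. Since the work of A.N. Liv\v{s}ic \cite{Li71} on hyperbolic systems it has been found in many settings that when $f$ is smooth, $h$ must be much better than measurable; a parabolic example is \cite{AFU11}. For horocycle flows the matter has particular importance, because M. Ratner \cite{Ra86} reduced the isomorphism problem for their smooth time changes, on any surface of finite area, to the recognition of measurable coboundaries. L. Flaminio and G. Forni \cite{FF03} characterised the coboundaries with transfer functions in Sobolev spaces by means of invariant distributions. They later proved that on a \emph{compact} surface every smooth measurable coboundary is an $L^2$ coboundary \cite[Lemma 1]{FF18}, which completes the solution of the problem in that case. Their argument relies on the fact that ergodic integrals with large $L^2$ norm are large on a set of definite measure. In the presence of continuous spectrum the $L^2$ mass can instead escape into a cusp, and to our knowledge the measurable coboundaries have not previously been determined for any non-compact surface of finite area.

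In this article we determine them for the modular surface. Let $G:=\SL_2(\R)$, $\Gamma:=\SL_2(\Z)$ and $M:=\Gamma\backslash G$, and let $m$ be the invariant probability measure on $M$. We identify $\Gamma g$ with the lattice of row vectors $\Lambda=\Z^2g$, and write $\Lambda^*$ for the set of its primitive vectors. The horocycle flow is $\Lambda\mapsto\Lambda u_t$, where $(x,y)u_t:=(x,y+tx)$. For each $y>0$ the lattices with $(0,y)\in\Lambda^*$ form a periodic orbit of period $y^2$, and there are no other periodic orbits. Let $p_f(y)$ be the average of $f$ over this orbit, extend $p_f$ to an even function, and define
\[R_f(y):=\int_0^yp_f(w)\,dw.\]
By derivatives of $f$ we mean derivatives along left-invariant vector fields. Our main result is the following:

\begin{theorem}\label{th:main}
Let $f\colon M\to\R$ have the two properties:
\begin{enumerate}[F1.]
\item\label{it:smooth}
The function $f$ is smooth, it and each of its derivatives are bounded, and $\int f\,dm=0$.
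\item\label{it:saving}
For some $\delta>0$ we have $|R_f(y)|+|yp_f(y)|=O(y^{-\delta})$ as $y\to\infty$.
\end{enumerate}
Then $f$ is a measurable coboundary if and only if both of the following hold:
\begin{enumerate}[C1.]
\item\label{it:periodic}
The integral $\int_0^\infty|R_f(y)|\,dy$ is finite.
\item\label{it:cusp}
The projection of $f$ to the cuspidal subspace of $L^2(m)$ is an $L^2$ coboundary.
\end{enumerate}
In that case the transfer function $h$ differs by an element of $L^2(m)$ from
\begin{equation}\label{eq:poles}
\Lambda\mapsto\frac12\sum_{(x,y)\in\Lambda^*}\frac{R_f(y)}{x},
\end{equation}
the series being summed as in \S\ref{ss:end}, and
\begin{equation}\label{eq:tail}
\lim_{\lambda\to\infty}\lambda\,m\{|h|>\lambda\}=\frac{12}{\pi^2}\int_0^\infty|R_f(y)|\,dy.
\end{equation}
In particular $h$ is integrable if and only if $f$ has zero integral over every periodic orbit, and then $h\in L^2(m)$.
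\end{theorem}

Condition C\ref{it:cusp} belongs to the existing theory. By \cite[Theorems 1.1--1.3]{FF03} it holds precisely when $f$ is annihilated by the two horocycle-invariant distributions attached to each Maass cusp form. The new phenomenon lies in C\ref{it:periodic}: the periodic data of $f$ are required to decay, but not to vanish.

We prove Theorem \ref{th:main} in \S\ref{se:proof} and apply it in \S\ref{se:ex}. There we show that for functions which converge rapidly at the cusp, including all those of compact support, C\ref{it:periodic} holds exactly when the integrals of $f$ over periodic orbits are bounded. This happens exactly when a Mellin transform of $f$ vanishes at all nontrivial zeros of $\zeta$. For these functions F\ref{it:saving} is automatic by the quasi-Riemann hypothesis, recently proved in \cite{OA26}, and we obtain a complete list of obstructions. That result plays no part in Theorem \ref{th:main} itself. We also classify the corresponding time changes, and construct non-integrable transfer functions on every cusped surface of finite area. We do not obtain a full classification on those other surfaces, and we do not know whether F\ref{it:saving} can be omitted from Theorem \ref{th:main}.

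\section{Proof of Theorem \ref{th:main}}\label{se:proof}

\subsection{Fundamentals: lattice sums and constant terms}
The group $G$ acts on functions on $M$ by $(gF)(\Lambda):=F(\Lambda g)$, and likewise on functions on $\R^2$. Put $S_Tf:=\int_0^Tu_tf\,dt$ and $a_t:=\diag(e^{t/2},e^{-t/2})$. Let $U$, $V$ and $X$ be the generators of $u_t$, of its transpose and of $a_t$. On the plane they act as $x\partial_y$, $y\partial_x$ and $\frac12(x\partial_x-y\partial_y)$. The Casimir operator
\[\Omega:=\left(X-\tfrac12\right)^2+UV\]
commutes with $G$. On the plane it equals $D^2$, where $D:=\frac12(1+x\partial_x+y\partial_y)$ is the injective, skew-adjoint generator of the unitary group $(e^{tD}\phi)(v)=e^{t/2}\phi(e^{t/2}v)$. Throughout this section functions on $\R^2$ and subsets of $\R^2$ are invariant under $v\mapsto-v$, the space $L^2(\R^2)$ consists of such functions, and $|B|$ denotes the area of $B$.

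Let $\Sigma\phi(\Lambda):=\frac12\sum_{v\in\Lambda^*}\phi(v)$. The \emph{constant term} of a function $F$ on $M$ is the function $F^\circ(v):=\int_0^1F(\Gamma u_\theta g)\,d\theta$, where $g\in G$ has bottom row $v$. Thus $f^\circ(0,y)=p_f(y)$. Both operations commute with $G$, and for bounded $F$ and integrable $\phi$ we have Siegel's formula
\begin{equation}\label{eq:siegel}
\int F\cdot\Sigma\phi\,dm=c\int_{\R^2}F^\circ\phi,\qquad c:=\frac{3}{\pi^2}.
\end{equation}
We require two classical facts from the spectral theory of $M$, for which see \cite{Go66}, \cite[Chapters XII--XIII]{La85} and \cite{Iw02}.
\begin{enumerate}[S1.]
\item\label{it:decomp}
There is a $G$-invariant orthogonal decomposition $L^2(m)=\mathbb{C}\oplus\mathcal{H}_{\mathrm m}\oplus\mathcal{H}_{\mathrm h}\oplus\mathcal{H}_{\mathrm e}$ in which the cuspidal subspace $\mathcal{H}_{\mathrm m}\oplus\mathcal{H}_{\mathrm h}$ is the kernel of $F\mapsto F^\circ$. On the Maass part $\mathcal{H}_{\mathrm m}$ the operator $-\Omega$ has pure point spectrum with a positive lower bound. On the part $\mathcal{H}_{\mathrm h}$ arising from holomorphic cusp forms and their conjugates, all of which have weight at least $12$, we have $\Omega\geq(11/2)^2$.
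\item\label{it:eis}
The map $E\phi:=\Sigma\phi-c\int\phi$, defined on $L^1\cap L^2$, extends to a bounded surjection $E\colon L^2(\R^2)\to\mathcal{H}_{\mathrm e}$. It satisfies $(E\phi)^\circ=\phi+\mathscr{W}\phi$, where $\mathscr{W}$ is a unitary involution such that $\mathscr{W}D=-D\mathscr{W}$.
\end{enumerate}
The second of these expresses the functional equation of the Eisenstein series. Together with \eqref{eq:siegel} it gives $\|E\|\leq1$ and
\begin{equation}\label{eq:isom}
\mathscr{W}F^\circ=F^\circ,\qquad\|F\|_2^2=\tfrac c2\|F^\circ\|_2^2\qquad(F\in\mathcal{H}_{\mathrm e}).
\end{equation}
Subscripts $\mathrm m$, $\mathrm h$ and $\mathrm e$ will denote the components in S\ref{it:decomp}. We also use the standard fact that a cocycle over the flow which is bounded in $L^2(m)$ has the form $u_Th_0-h_0$ with $h_0\in L^2(m)$.

\subsection{The renormalised integrals and their cuspidal part}\label{ss:cusp}
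Let $f$ satisfy F\ref{it:smooth} and F\ref{it:saving}. We use the method of Ratner \cite{Ra87} and Burger \cite{Bu90} in a form close to that of Ravotti \cite{Rv21}. For $t\geq0$ define
\[I(t):=e^{-t/2}a_{-t}S_{e^t}f=e^{t/2}\int_0^1u_sa_{-t}f\,ds.\]
By F\ref{it:smooth} this is a smooth path of smooth vectors in $L^2(m)$. Differentiating in $t$ replaces $f$ with $(\frac12-X)f$, so $I$ and $I'$ are $O(e^{t/2})$. Since $S_T(UVf)=u_TVf-Vf$, we also have
\begin{equation}\label{eq:ode}
I''=\Omega I+r,\qquad\|r(t)\|_2\leq2e^{-t/2}\|Vf\|_2,
\end{equation}
and each component of $I$ satisfies the corresponding equation. Error terms in this subsection and the next are measured in $L^2$.

On $\mathcal{H}_{\mathrm h}$ let $N:=\Omega^{1/2}\geq11/2$ and $Y_\pm:=I_{\mathrm h}\pm N^{-1}I_{\mathrm h}'$, so that $Y_\pm'=\pm NY_\pm\pm N^{-1}r_{\mathrm h}$. We integrate the equation for $Y_-$ from $0$ and that for $Y_+$ from $\infty$, the latter being permissible because $Y_+=O(e^{t/2})$. This gives $Y_\pm=O(e^{-t/2})$. Hence $S_Tf_{\mathrm h}$ is bounded in $L^2(m)$, and $f_{\mathrm h}$ is always an $L^2$ coboundary.

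We claim that if $I_{\mathrm m}(t)\to0$ in measure then $f_{\mathrm m}$ is also an $L^2$ coboundary. On $\mathcal{H}_{\mathrm m}$ let $N:=(-\Omega)^{1/2}$. By \eqref{eq:ode} the two functions $e^{\pm itN}(I_{\mathrm m}\pm iN^{-1}I_{\mathrm m}')$ have derivative $O(e^{-t/2})$, so there exist $\gamma_\pm\in\mathcal{H}_{\mathrm m}$ such that
\[I_{\mathrm m}(t)=e^{itN}\gamma_++e^{-itN}\gamma_-+O(e^{-t/2}).\]
Since $N$ has pure point spectrum, Dirichlet's approximation theorem provides $t_k\to\infty$ such that $e^{\pm it_kN}$ converge strongly to the identity. For each $t$ the main term above is therefore the $L^2$ limit of $I_{\mathrm m}(t+t_k)$, which by hypothesis is zero. Thus $I_{\mathrm m}(t)=O(e^{-t/2})$, and the claim follows.

\subsection{The Eisenstein part}
Write $p:=p_f$ and $R:=R_f$, and define
\[b_T(x,y):=\frac{R(y+Tx)-R(y)}{x},\qquad\beta:=b_1,\]
so that $b_T(x,y)=T\beta(Tx,y)$. By F\ref{it:smooth} and F\ref{it:saving} we have $|R(y)|\leq C(1+|y|)^{-\delta}$ and $|p(y)|\leq C(1+|y|)^{-1-\delta}$. Put $y':=y+x$. If $|y|\leq|y'|$ then
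\[|\beta(x,y)|\leq C'(1+|y|)^{-\delta}(1+|y'|)^{-1},\]
by the mean value theorem when $|x|\leq\frac12(1+|y'|)$ and by the bound on $R$ otherwise. Since $\beta$ is symmetric in $y$ and $y'$, it is bounded and belongs to $L^q(\R^2)$ whenever $q>1$ and $q(1+\delta)>2$. Fix such a $q<2$, and note that $\beta\in L^2(\R^2)$. We claim that
\begin{equation}\label{eq:model}
\sup_{T\geq1}\|S_Tf_{\mathrm e}-Eb_T\|_2<\infty.
\end{equation}

Let $J(t):=I(t)^\circ=I_{\mathrm e}(t)^\circ$. By \eqref{eq:isom} and \eqref{eq:ode} we have the wave equation $J''=D^2J+O(e^{-t/2})$, and as in \cite{LP76} we separate its two travelling waves. The derivative of $e^{-tD}(J'+DJ)$ is $O(e^{-t/2})$, so
\begin{equation}\label{eq:wave}
J'+DJ=e^{tD}\gamma+O(e^{-t/2})
\end{equation}
for some $\gamma\in L^2(\R^2)$. To identify $\gamma$ let $H(t):=e^{-tD}J(t)$. From the definitions,
\[H(t)(x,y)=\int_0^1f^\circ(e^{-t}x,y+sx)\,ds,\]
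and as $t\to\infty$ this converges boundedly a.e.\ to $\int_0^1p(y+sx)\,ds=\beta(x,y)$. On the other hand \eqref{eq:wave} says that $H'+2DH\to\gamma$. Integrating over $[t,t+1]$ and letting $t\to\infty$ gives $\gamma=2D\beta$ in the sense of distributions. In particular $\beta$ belongs to the domain of $D$.

Now let $Q(t):=J(t)-e^{tD}\beta-e^{-tD}\mathscr{W}\beta$. By \eqref{eq:wave} we have $Q'+DQ=O(e^{-t/2})$. Since $\mathscr{W}Q=Q$, an application of $\mathscr{W}$ gives the same bound for $Q'-DQ$, and hence for $Q'$ and $DQ$ separately. It follows that $Q(t)=Q_\infty+O(e^{-t/2})$ for some $Q_\infty$. As $D$ is closed we have $DQ_\infty=0$, so that $Q_\infty=0$. But $Q(t)$ is the constant term of $I_{\mathrm e}(t)-Ee^{tD}\beta$, so by \eqref{eq:isom}
\begin{equation}\label{eq:model2}
I_{\mathrm e}(t)=Ee^{tD}\beta+O(e^{-t/2}).
\end{equation}
Since $e^{tD}\beta=e^{-t/2}a_{-t}b_{e^t}$, this proves \eqref{eq:model}.

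\subsection{Pairs of lattice points}
For a measurable set $B\subset\R^2$ of finite area let $B_T:=\{(x,y)\colon(Tx,y)\in B\}$. The function $n_T:=\Sigma\mathbf{1}_{B_T}$ counts the pairs $\pm v$ of primitive vectors in $B_T$. We will need an absolute constant $C_0$ such that
\begin{equation}\label{eq:pairs}
\int_1^2\int n_T(n_T-1)\,dm\,dT\leq C_0|B|^2.
\end{equation}
This is essentially a calculation of W.M. Schmidt \cite{Sc60}, which we reproduce.

Let $\mathcal{F}$ be a fundamental domain for the left action of $\Gamma$ on the real matrices with determinant in $[1,2]$. The map $(\Gamma g,T)\mapsto\Gamma g\diag(T,1)$ carries $dm\,dT/T$ to a Haar measure of $\mathrm{GL}_2^+(\R)$, which on $\mathcal{F}$ is comparable to Lebesgue measure $dg$ on the four entries. Identify a matrix with its pair of rows. The left-hand side of \eqref{eq:pairs} is then at most a constant times $\int_{\mathcal{F}}\sum_A\mathbf{1}_{B\times B}(Ag)\,dg$, where $A$ runs over the integer matrices with positive determinant and primitive first row. Each such $A$ is uniquely the product of a matrix $\left(\begin{smallmatrix}1&0\\j&k\end{smallmatrix}\right)$ with $0\leq j<k$ and, on the right, an element of $\Gamma$. Left multiplication by the former has Jacobian $k^2$. The last integral therefore equals
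\[\sum_{k\geq1}\frac1k\operatorname{vol}\{g\in B\times B\colon k\leq\det g\leq2k\}.\]
This is at most $2|B|^2$, since $\sum_{d/2\leq k\leq d}1/k\leq2$ for every $d>0$.

\subsection{Necessity of the two conditions}
Suppose that $f$ is a measurable coboundary. Since the flow preserves $m$, the distributions of the functions $S_Tf$ form a tight family, and in particular $I(t)\to0$ in measure. For $\phi\in L^1\cap L^2$ we have $\|Ee^{tD}\phi\|_1\leq2ce^{-t/2}\|\phi\|_1$. Approximating $\beta$ in $L^2$ by such functions, we see from \eqref{eq:model2} that $I_{\mathrm e}(t)\to0$ in $L^1(m)$. Since also $I_{\mathrm h}(t)\to0$, it follows that $I_{\mathrm m}(t)\to0$ in measure, and \S\ref{ss:cusp} yields C\ref{it:cusp}. In view of \eqref{eq:model} the family $(Eb_T)_{T\geq1}$ must then be tight.

Let $\alpha(\kappa):=|\{|\beta|>\kappa\}|$. We claim that $\kappa\alpha(\kappa)$ is bounded on $(0,\infty)$. Supposing otherwise, we will find times at which a single lattice point makes a large contribution to $Eb_T$ that the remaining points do not cancel. Fix $\varepsilon\in(0,1)$ and then $\eta\in(0,1)$ so small that
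\begin{equation}\label{eq:constants}
\frac{64\,\varepsilon^{2-q}}{2-q}\leq\frac c8,\qquad C_0(2\varepsilon^{-q}\eta)^2\leq\frac{c\eta}8,\qquad2\varepsilon^{-q}\eta\leq\frac12.
\end{equation}
Let $K\geq\|\beta\|_\infty$ be arbitrary and choose $\kappa_0$ with $\kappa_0\alpha(\kappa_0)\geq2K$. The function $s^q\alpha(s)$ is bounded by $\|\beta\|_q^q$, so we may choose $\kappa\in(0,\kappa_0]$ at which it is at least half of its supremum over that interval. Since $q>1$ we obtain
\[\kappa\alpha(\kappa)\geq K,\qquad\alpha(s)\leq2(\kappa/s)^q\alpha(\kappa)\quad(0<s\leq\kappa).\]
Put $T_0:=\alpha(\kappa)/\eta$, which is at least $1$ because $\kappa\leq\|\beta\|_\infty$. For $T\in[T_0,2T_0]$ let $\lambda:=T\kappa\geq K$ and
\[B:=\{|b_T|>\lambda\},\qquad B':=\{|b_T|>\varepsilon\lambda\},\qquad n:=\Sigma\mathbf{1}_B,\qquad n':=\Sigma\mathbf{1}_{B'}.\]
Then $|B|=\alpha(\kappa)/T\geq\eta/2$, while $B'=\{|\beta|>\varepsilon\kappa\}_T$ has area at most $2\varepsilon^{-q}\eta$. By applying \eqref{eq:pairs} to the set $\{|\beta|>\varepsilon\kappa\}_{T_0}$ we may fix $T\in[T_0,2T_0]$ such that $\int n'(n'-1)\,dm\leq c\eta/8$. The indicator function of $\{n=n'=1\}$ is at least $n-n'(n'-1)$, so \eqref{eq:siegel} gives
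\begin{equation}\label{eq:events}
m\{n=n'=1\}\geq\frac{3c\eta}8,\qquad m\{n'=0\}\geq\frac12.
\end{equation}

Let $\phi$ equal $b_T$ outside $B'$ and $0$ on $B'$. We have
\[\|\phi\|_2^2\leq T\int_0^{\varepsilon\kappa}2s\,\alpha(s)\,ds\leq\frac{4\varepsilon^{2-q}}{2-q}\,T\kappa^2\alpha(\kappa)\leq\frac{4\varepsilon^{2-q}}{2-q}\,\eta\lambda^2,\]
so $m\{|E\phi|>\lambda/4\}\leq c\eta/8$ by Chebyshev's inequality and \eqref{eq:constants}. Removing this set from the two sets in \eqref{eq:events} leaves sets $M_1$ and $M_0$ respectively, each of measure at least $c\eta/4$. Now
\[Eb_T+a=\Sigma(b_T\mathbf{1}_{B'})+E\phi,\qquad a:=c\int_{B'}b_T,\]
and the right-hand side has modulus at least $3\lambda/4$ on $M_1$ and at most $\lambda/4$ on $M_0$. Hence $|Eb_T|\geq\lambda/4$ on $M_1$ if $|a|\leq\lambda/2$, and on $M_0$ otherwise. In both cases $m\{|Eb_T|\geq K/4\}\geq c\eta/4$. As $\eta$ does not depend on $K$, this contradicts tightness and proves the claim.

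It follows that the area $|\{|b_T|>1\}|=\alpha(1/T)/T$ is bounded in $T$. By F\ref{it:saving} we have $b_T(x,y)\to-R(y)/x$ as $T\to\infty$ whenever $x\neq0$, so Fatou's lemma gives
\[2\int_\R|R(y)|\,dy=\bigl|\{(x,y)\colon|R(y)|>|x|\}\bigr|<\infty.\]
This is C\ref{it:periodic}. (The recovery of an $L^1$ norm from level sets of difference quotients also appears in \cite{GY21}.)

\subsection{Completion of the proof}\label{ss:end}
We first give a meaning to \eqref{eq:poles}. For any odd $R\in L^1(\R)$ let $\psi(x,y):=R(y)/x$. Write $\psi=\psi_1+\psi_2$, where both terms are odd in $x$, the first vanishes outside a set of finite area and the second is square-integrable. Define
\[P_R:=\Sigma\psi_1+E\psi_2,\]
noting that the first sum has a.e.\ only finitely many nonzero terms. Two choices of $\psi_1$ differ by an element of $L^1\cap L^2$ with integral zero, on which $\Sigma$ and $E$ agree. So $P_R$ does not depend on the choice, and it is linear in $R$. For any $\lambda>0$ we may take $\psi_1:=\psi\mathbf{1}_{\{|\psi|>\lambda\}}$, since $|\{|\psi|>\lambda\}|=2\|R\|_1/\lambda$ and then $\|\psi_2\|_2^2=2\lambda\|R\|_1$. This choice shows that
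\begin{equation}\label{eq:weak}
\lambda\,m\{|P_R|>\lambda\}\leq4\|R\|_1.
\end{equation}

Now assume C\ref{it:periodic} and C\ref{it:cusp}, take $R=R_f$, and choose $\psi_1$ as above. Since $u_T\psi-\psi=b_T\in L^2(\R^2)$, the function $u_T\psi_1-\psi_1$ is square-integrable. It vanishes outside a set of finite area and is therefore integrable. Its integral is zero, because $\psi_1$ is integrable on every vertical line with $x\neq0$ and $u_T$ acts on that line by translation. Thus $u_TP_R-P_R=Eb_T$. By \eqref{eq:model} and C\ref{it:cusp} the cocycle $S_Tf-(u_TP_R-P_R)$ is bounded in $L^2(m)$ for $T\geq1$, and hence for all $T$ by the cocycle identity. We conclude that $f$ has a transfer function $h=P_R+h_0$ with $h_0\in L^2(m)$.

It remains to prove \eqref{eq:tail}. A square-integrable function has tail $o(1/\lambda)$, so it suffices to show that $\lambda\,m\{|P_R|>\lambda\}\to2c\|R\|_1$ for every odd $R\in L^1(\R)$. By linearity and \eqref{eq:weak} we may suppose that $R$ is bounded and supported in some interval $[-Y,Y]$. Take $\psi_1:=\psi\mathbf{1}_{\{|x|<1/(4Y)\}}$. Any two vectors in the support of $\psi_1$ have determinant at most $\frac12$ in modulus, so at most one pair $\pm v$ contributes to $\Sigma\psi_1$. For large $\lambda$ we therefore have
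\[m\{|\Sigma\psi_1|>\lambda\}=c\,|\{|\psi_1|>\lambda\}|=2c\|R\|_1/\lambda.\]
Since $E\psi_2\in L^2(m)$, the theorem follows.\qed

\section{Applications and examples}\label{se:ex}

\subsection{Rapidly convergent functions and the zeros of $\zeta$}
Let $\ell(\Lambda)$ be the length of a shortest nonzero vector of $\Lambda$. Let $\mathscr{S}$ be the space of smooth $f\colon M\to\R$ such that, for some constant $f(\infty)$, the function $f-f(\infty)$ and each of its derivatives are $O(\ell^k)$ for every $k$. The relation between long closed horocycles and the zeros of $\zeta$ was found by Zagier \cite{Za81}, see also \cite{Sa81}, and the continuation of $Z_f$ below is a form of the Rankin--Selberg method used there.

\begin{theorem}\label{th:zeta}
Let $f\in\mathscr{S}$ satisfy $\int f\,dm=0$. Then
\[Z_f(s):=\zeta(s)\int_0^\infty p_f(y)\,y^{1-s}\,dy\qquad(1<\re s<2)\]
extends holomorphically to $\re s<2$, and the following are equivalent:
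\begin{enumerate}[(i)]
\item condition C\ref{it:periodic} holds;
\item $Z_f$ vanishes at each nontrivial zero of $\zeta$, to at least the order of that zero;
\item the integral of $f$ over the orbit of period $L$ is $O(L^{-1/2})$ as $L\to\infty$;
\item the integrals of $f$ over the periodic orbits form a bounded set.
\end{enumerate}
The function $f$ is a measurable coboundary if and only if it satisfies these conditions and C\ref{it:cusp}.
\end{theorem}

The assumption of zero mean is necessary by the ergodic theorem. In the ``only if'' part of the last assertion, and nowhere else in the proof, we use the theorem of the preprint \cite{OA26} that $\zeta(s)\neq0$ for $\re s>7/8$. Any zero-free half-plane $\re s>\sigma_0$ with $\sigma_0<1$ would serve, such as the one in \cite{Ji26}.

\begin{proof}
On the plane we have $|v|^2\partial_x=2xX+yU+yV$ and $|v|^2\partial_y=-2yX+xU+xV$. Moreover every lattice containing $v$ satisfies $\ell\leq|v|$. It follows that $f^\circ$ extends smoothly to the origin and that $|\partial^\nu f^\circ(v)|\leq C_\nu(1+|v|)^{-|\nu|}$ for every multi-index $\nu$. Bounds of the same form hold for
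\[\Phi(v):=\sum_{n\geq1}n^{-2}f^\circ(v/n).\]
For every even Schwartz function $\phi$, formula \eqref{eq:siegel} and the vanishing of $\int f\,dm$ give
\[\int f(\Lambda)\sum_{v\in\Lambda}\phi(v)\,dm(\Lambda)=2c\int_{\R^2}\Phi\phi.\]
A unimodular lattice is its own dual with respect to the determinant form. By Poisson summation the left-hand side is therefore unchanged when $\phi$ is replaced by its Fourier transform with respect to that form, and so $\Phi$ is its own Fourier transform. The bounds above show that any polynomial multiple of $\Phi$ has integrable derivatives of all sufficiently high orders. Hence the Fourier transform of $\Phi$ decreases rapidly at infinity together with its derivatives, and we conclude that $\Phi$ is a Schwartz function.

Let $\Pi(y):=y^2p_f(y)$, which is the integral of $f$ over the orbit of period $y^2$, and let $\Psi(y):=y^2\Phi(0,y)=\sum_{n\geq1}\Pi(y/n)$. Both functions are $O(y^2)$, so M\"obius inversion gives $\Pi(y)=\sum_{n\geq1}\mu(n)\Psi(y/n)$. The integral defining $Z_f$ thus converges absolutely for $1<\re s<2$, and
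\[Z_f(s)=\int_0^\infty\Psi(y)y^{-s-1}\,dy.\]
The right-hand side is holomorphic for $\re s<2$ and decreases faster than any power of $|s|$ in each closed vertical strip there. By Mellin inversion, for $\sigma=3/2$ we have
\begin{equation}\label{eq:mellin}
\begin{aligned}
\Pi(y)&=\frac1{2\pi i}\int_{\re s=\sigma}\frac{Z_f(s)}{\zeta(s)}\,y^s\,ds,\\
R_f(y)&=\frac1{2\pi i}\int_{\re s=\sigma}\frac{Z_f(s)}{(s-1)\zeta(s)}\,y^{s-1}\,ds.
\end{aligned}
\end{equation}
Neither integrand has a pole at $s=1$. In the strip $-1\leq\re s\leq2$ the function $1/\zeta$ is polynomially bounded on every vertical line at positive distance from the zeros, and on a sequence of horizontal segments whose heights tend to $\pm\infty$; see \cite[Theorems 9.2, 9.6(B) and 9.7]{Ti86}. We may therefore move the contours in \eqref{eq:mellin} to any such vertical line provided that no pole is crossed, and doing so yields $|R_f(y)|+|yp_f(y)|=O(y^{\sigma-1})$.

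If (ii) holds then we may take $\sigma=-1$, which gives (i), (iii) and F\ref{it:saving}. Clearly (iii) implies (iv). If (iv) holds then $Z_f(s)/\zeta(s)=\int_0^\infty\Pi(y)y^{-s-1}dy$ is holomorphic for $0<\re s<2$, which gives (ii). If (i) holds then the same reasoning applies to $Z_f(s)/((s-1)\zeta(s))=\int_0^\infty R_f(y)y^{-s}dy$. The four conditions are thus equivalent, and by Theorem \ref{th:main} they are sufficient in conjunction with C\ref{it:cusp}. Finally, by \cite{OA26} we may take $\sigma=15/16$ whether or not (ii) holds. So F\ref{it:saving} is always satisfied, and Theorem \ref{th:main} gives necessity.
\end{proof}

Every nontrivial zero imposes a genuine restriction. To see this let $f=\Sigma\phi$, where $\phi\in C_c^\infty(\R^2\setminus\{0\})$ is even with integral zero. Then $f$ is compactly supported and belongs to $\mathcal{H}_{\mathrm e}$. Put $\bar\phi(x):=\int\phi(x,w)\,dw$. A lattice with primitive vector $(0,y)$ meets the line $x=n/y$ in a progression of step $y$, of which the proportion $\varphi(n)/n$ is primitive, where $\varphi$ is Euler's function. Averaging over the periodic orbit gives
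\begin{equation}\label{eq:rows}
p_f(y)=\phi(0,y)+\frac1y\sum_{n\geq1}\frac{\varphi(n)}n\,\bar\phi(n/y).
\end{equation}
If $\phi$ is supported away from the vertical axis then, computing for $\re s>2$ and continuing analytically, we find that $Z_f(s)=\zeta(s-1)\int_0^\infty\bar\phi(x)x^{s-2}dx$. For a nontrivial zero $\rho$ we have $\zeta(\rho-1)\neq0$, so $\phi$ can be chosen with $Z_f(\rho)\neq0$.

\subsection{Cusped surfaces and non-integrable transfer functions}
The simplest instances of \eqref{eq:poles} require no spectral theory, and they show that compactness cannot be dropped from \cite[Lemma 1]{FF18} for any surface of finite area.

\begin{theorem}\label{th:cusped}
Let $\Delta$ be a non-uniform lattice in $G$ which contains $-\mathrm{Id}$. Then there is a measurable coboundary $f\in C_c^\infty(\Delta\backslash G)$ for the horocycle flow whose transfer function is not locally integrable.
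\end{theorem}

\begin{proof}
After a conjugation we may suppose that the upper triangular elements of $\Delta$ are the matrices $\pm u_n$ with $n\in\Z$. By Shimizu's lemma every other element has lower left entry of modulus at least $1$. Consider the map
\[(\theta,x,y)\mapsto\Delta u_\theta\begin{pmatrix}1/y&0\\x&y\end{pmatrix},\qquad(\theta,x,y)\in\R/\Z\times\left(-\tfrac14,\tfrac14\right)\times(1,2).\]
The lower left entry of $g'g^{-1}$ is, up to sign, the determinant of the bottom rows of $g$ and $g'$, and for two matrices of the above form this is less than $1$ in modulus. The map is therefore injective. It provides coordinates on an open set, in which Haar measure is a multiple of Lebesgue measure and the flow satisfies $\dot x=0$ and $\dot y=x$.

Choose a nonzero $R\in C_c^\infty(1,2)$ and an even $\omega\in C_c^\infty(-\frac14,\frac14)$ with $0\leq\omega\leq\omega(0)=1$. Define $f:=\omega(x)R'(y)$ and $h:=\omega(x)R(y)/x$, both extended by zero. Points with $x=0$ are periodic, and along every non-periodic orbit $h$ is smooth with derivative $f$. Thus $h$ is a transfer function for $f$, and it is not locally integrable.
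\end{proof}

\subsection{Time changes and measurable isomorphism}
For $\tau\in\mathscr{S}$ with $\inf\tau>0$ let $\phi^\tau$ be the flow on $M$ generated by $U/\tau$. It preserves the measure $\tau\,dm$, and its period on a closed horocycle is the integral of $\tau$ over that horocycle.

\begin{theorem}\label{th:time}
Let $\tau_1,\tau_2\in\mathscr{S}$ have positive infima and equal integrals. Then $\phi^{\tau_1}$ and $\phi^{\tau_2}$ are measurably isomorphic if and only if $\tau_1-\tau_2$ satisfies C\ref{it:cusp} and the periods of the two flows on the same closed horocycle differ by a uniformly bounded amount. Furthermore there is a positive $\tau\in1+C_c^\infty(M)$ such that $\phi^\tau$ is measurably isomorphic, but not topologically conjugate, to the horocycle flow.
\end{theorem}

\begin{proof}
Ratner's theorem \cite{Ra86}, see also \cite{AFR22}, applies to time changes with equal integrals which are bounded away from zero and have bounded derivatives. It states that every isomorphism between them has the form $\Gamma g\mapsto\Gamma g_0g\,u_{w(\Gamma g)}$, where $w$ is measurable and $g_0\in G$ normalises $\Gamma$. Since $\Gamma$ is its own normaliser in $G$, we may take $g_0$ to be the identity. The conjugacy equation then says that $h(\Lambda):=\int_0^{w(\Lambda)}\tau_2(\Lambda u_t)\,dt$ is a transfer function for $\tau_1-\tau_2$. Conversely a transfer function determines $w$, and thereby an isomorphism, through the same formula. The first assertion now follows from Theorem \ref{th:zeta}.

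For the second, let $f$ be as in the proof of Theorem \ref{th:cusped} with $\Delta=\Gamma$, and extend $R$ to an odd function. Then $f=\Sigma\phi$ with $\phi(x,y)=\omega(x)R'(y)$, so $\bar\phi=0$ and \eqref{eq:rows} gives $p_f=R'$. Choose $R$ so that $|R'|\leq\frac12$ and $y\mapsto y^2(1+R'(y))$ is not injective on $(1,2)$, and let $\tau:=1+f$. Since $f$ is a measurable coboundary, $\phi^\tau$ is measurably isomorphic to the horocycle flow. It has two distinct periodic orbits with the same period, whereas the horocycle flow does not, so the two flows are not topologically conjugate.
\end{proof}

\end{document}
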